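\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\usepackage[margin=2.2cm]{geometry}

\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Lipschitz regularity under growth conditions]{Lipschitz regularity and its failure for convex variational integrals with standard growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that convexity and standard growth of the integrand do not force scalar minimizers to be locally Lipschitz in any dimension $n\geqslant 3$, although they do in the plane. The integrand in our counterexample is real analytic, has positive definite Hessian, and is uniformly $C^{1}$-close to the Dirichlet integrand.
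\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the boundedness of the gradient of scalar local minimizers of
\begin{align}
	\label{func}
	v\mapsto \int_{\Omega}F(Dv)\,dx,
\end{align}
where $\Omega\subset\R^{n}$ is open, $n\geqslant 2$, and $F:\R^{n}\to\R$ is convex and satisfies
\begin{align}
	\label{growth}
	L^{-1}|\xi|^{p}-L\leqslant F(\xi)\leqslant L(1+|\xi|^{q})
\end{align}
with $1<p\leqslant q<\infty$. The case $p=q$ is called standard growth. For uniformly elliptic fully nonlinear operators multiplied by a degenerate or singular factor $\Phi(x,|Du|)$, Baasandorj, Byun, Lee and Lee \cite{BBLL} proved that growth conditions on $\Phi$, with no assumption on its derivatives, give a H\"older continuous gradient. They modelled these conditions on those of the calculus of variations. For \eqref{func} itself, a more basic question has, as far as we know, remained open:
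\begin{quote}
	\emph{If $F$ is convex and has standard growth, is every local minimizer locally Lipschitz?}
\end{quote}
When $F$ is analytic and $D^{2}F>0$, Lipschitz minimizers are analytic by the De Giorgi--Nash theorem and classical elliptic theory. For such $F$ the question is therefore whether the solution of Hilbert's nineteenth problem survives when uniform ellipticity is weakened to standard growth. We recall what is known.

\begin{enumerate}
	\item[1.] Standard growth alone gives H\"older continuity of minimizers \cite{GG}. Lipschitz continuity holds if, in addition, $F$ is as uniformly convex as $|\xi|^{p}$, at least for large $|\xi|$, see \cite{FF,FFM}. It also holds for integrands of special form, such as orthotropic ones \cite{BBLV,LOS}. For a class of equations lacking strong monotonicity, Koch and Sch\"affner \cite{KS} obtained higher integrability estimates for the gradient.
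	\item[2.] Chipot and Evans \cite{CE} proved Lipschitz continuity when $D^{2}F(\xi)$ tends to a positive definite limit as $|\xi|\to\infty$. Closeness at infinity in a weaker sense gives higher integrability \cite{SS}. Non-Lipschitz minimizers are known for nonconvex multi-well energies \cite{DKZ}.
	\item[3.] The convex examples with unbounded gradient known to us either have nonstandard growth, as in \cite{Gi,Ma}, or concern vector-valued maps, as in \cite{SY}. See also \cite{DF} for recent examples in the nonuniformly elliptic theory. The scalar singular minimizer in $\R^{4}$ found by Mooney \cite{Mo} is Lipschitz but not $C^{1}$.
	\item[4.] In the plane, the continuity of the gradient for very degenerate problems is studied in \cite{DS,LT}, starting from solutions that are Lipschitz. When $p<q$, the usual Lipschitz estimates require bounds on $D^{2}F$ and on $q/p$, see \cite{Ma,BS}.
\end{enumerate}

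Our main result answers the question in the negative.

\begin{thm}[Failure of Lipschitz regularity]
	\label{thm:main}
	Let $n\geqslant 3$ and $\varepsilon>0$. There is a real analytic function $F:\R^{n}\to\R$ with $F(0)=0$, $DF(0)=0$ and
	\begin{align}
		\label{close}
		D^{2}F(\xi)>0,\qquad \Big|F(\xi)-\tfrac12|\xi|^{2}\Big|+|DF(\xi)-\xi|\leqslant\varepsilon\qquad\text{for all }\xi\in\R^{n},
	\end{align}
	and there is a local minimizer $u$ of \eqref{func} in $B_{1}$, such that $u\in W^{1,s}(B_{1})$ for every $s<\infty$, but $Du$ is not essentially bounded in any neighborhood of any point of $B_{1}$ on the $x_{1}$-axis.
\end{thm}

The restriction on the dimension is sharp.

\begin{thm}[Lipschitz regularity in the plane]
	\label{thm:plane}
	Let $n=2$, and let $F$ be convex and satisfy \eqref{growth} with any $1<p\leqslant q<\infty$. Then every local minimizer $u$ of \eqref{func} is locally Lipschitz. More precisely, if $B_{8R}\Subset\Omega$ and $R^{-2}\int_{B_{8R}}F(Du)\,dx\leqslant\mathcal{E}$, then
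	\begin{align*}
		\norm{Du}_{L^{\infty}(B_{R})}\leqslant c(p,q,L,\mathcal{E}).
	\end{align*}
\end{thm}

For the integrand of Theorem \ref{thm:main}, the quantities $F(\xi)$, $DF(\xi)\cdot\xi$ and $|DF(\xi)|^{2}$ are all comparable to $|\xi|^{2}$ on $\R^{n}$. The theorem shows that the uniform convexity in \cite{FF,FFM} cannot be replaced by $D^{2}F>0$. It also shows that Lipschitz regularity, which is stable under $C^{2}$-small perturbations of the Dirichlet integrand, is unstable under convex $C^{1}$-small ones.

The scheme of the proof resembles that of \cite{BBLL}, which builds on Imbert and Silvestre \cite{IS}. One subtracts an affine function, keeps the shifted problem in a small regime, compares it with a model problem by an approximation lemma whose constants do not see the degeneracy, and repeats this on smaller and smaller sets. In \cite{BBLL} the slopes of the affine functions converge. Here we design the model problem so that each step increases the slope by $e_{3}$. The new ingredient is an explicit barrier that performs one such step. Theorem \ref{thm:plane} follows by comparison with affine functions of large slope. The degree argument used there is adapted from Iwaniec, Kovalev and Onninen \cite{IKO}.

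Section \ref{sec2} contains the notation, the small regime and two auxiliary results. The barriers are built in Section \ref{sec3}, and the approximation lemma is proved in Section \ref{sec4}. Sections \ref{sec5} and \ref{sec6} contain the proofs of the two theorems.

\section{Preliminaries}
\label{sec2}

\subsection{Notation and definitions}

We write $B_{r}$ for an open ball of radius $r$, centered at the origin unless the context indicates otherwise. The letter $c$ denotes positive constants that may change from line to line. In Sections \ref{sec2}--\ref{sec5} they are absolute unless a dependence is displayed. In $\R^{3}$ we use the boxes and lateral boundaries
\begin{align*}
	\Omega_{r}:=(-1,1)\times(-r,r)^{2},\qquad \Gamma_{r}:=\{x\in\overline{\Omega}_{r}:\max\{|x_{2}|,|x_{3}|\}=r\},
\end{align*}
and the order-reversing involution
\begin{align*}
	u^{\sharp}(x):=-u(x_{1},-x_{2},-x_{3}).
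\end{align*}
The polynomials
\begin{align*}
	P_{k}(x):=x_{1}x_{2}+\big(k-\tfrac12\big)x_{3},\qquad k=0,1,2,\dots,
\end{align*}
satisfy $P_{k}^{\sharp}=P_{k}$. We also fix two sets of gradients,
\begin{align*}
	E_{0}:=\big[-\tfrac12,\tfrac12\big]\times[-6,6]\times\big[-\tfrac45,\tfrac45\big],\qquad
	E:=[-1,1]\times[-7,7]\times\big[-\tfrac{9}{10},\tfrac{9}{10}\big],
\end{align*}
so that $E_{0}+\overline{B}_{1/10}\subset E$.

\begin{defn}
	A function $u\in W^{1,1}_{\loc}(\Omega)$ with $F(Du)\in L^{1}_{\loc}(\Omega)$ is a local minimizer of \eqref{func} if $\int_{O}F(Du)\,dx\leqslant\int_{O}F(Dv)\,dx$ for every open $O\Subset\Omega$ and every $v\in u+W^{1,1}_{0}(O)$.
\end{defn}

\begin{defn}
	Let $H:\R^{3}\to\R$ be convex. A Lipschitz function $b$ on $\overline{\Omega}_{r}$ is an $H$-subsolution if there is $\sigma\in L^{\infty}(\Omega_{r};\R^{3})$ such that $\sigma\in\partial H(Db)$ a.e. and $\dv\sigma\geqslant0$ in distributions. By density, $\int\sigma\cdot D\psi\,dx\leqslant0$ for all $0\leqslant\psi\in W^{1,2}_{0}(\Omega_{r})$.
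\end{defn}

\subsection{Small regime}
\label{sec2-2}

Let $u$ be a minimizer for the integrand $F$. If $\xi_{0}\in\R^{n}$ and $l$ is affine, then $u-\xi_{0}\cdot x$ is a minimizer for the shifted integrand $F(\cdot+\xi_{0})-l$. If $\vartheta,r>0$, then $\vartheta u(rx)/r$ is a minimizer for $\vartheta^{2}F(\cdot/\vartheta)$.

Our shifted integrands will be close on $E$ to models of the form
\begin{align*}
	H_{g,\beta}(\xi):=g(\xi_{1})+\max\big\{\tfrac{\beta}{2}\xi_{2}^{2},\,\xi_{3}\big\},
\end{align*}
where $g\in C^{1}(\R)$ is convex and $\beta>0$. We have
\begin{align}
	\label{subdiff}
	\big(g'(\xi_{1}),\,\beta\varrho\,\xi_{2},\,1-\varrho\big)\in\partial H_{g,\beta}(\xi)
	\quad\text{if}\quad
	\begin{cases}
		\varrho=1\text{ and }\xi_{3}\leqslant\frac{\beta}{2}\xi_{2}^{2},\text{ or}\\
		\varrho\in[0,1]\text{ and }\xi_{3}=\frac{\beta}{2}\xi_{2}^{2},\text{ or}\\
		\varrho=0\text{ and }\xi_{3}\geqslant\frac{\beta}{2}\xi_{2}^{2}.
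	\end{cases}
\end{align}
Let $\varepsilon_{0}\in(0,1/100]$ be the absolute constant fixed in the proof of Lemma \ref{lem:barrier}. We say that a triple $(g,K,r)$, with $K\geqslant 1$ and $r>0$, is \emph{in the small regime} if $g\in C^{1,1}(\R)$ is even, $g(0)=0$, and
\begin{align*}
	g''\geqslant1\text{ a.e.},\qquad g''=K\text{ on }(-3r,3r),\qquad Kr^{2}\leqslant\varepsilon_{0}.
\end{align*}
In particular $r\leqslant 1/10$.

\subsection{Basic results}

The first lemma gives an estimate that depends only on the growth of $F$.

\begin{lem}
	\label{lem:CZ}
	Let $F\in C^{1}(\R^{3})$ be convex with $|F(\xi)-\frac12|\xi|^{2}|\leqslant30$. Then $|DF(\xi)-\xi|\leqslant11$. If $2\leqslant s<\infty$, $\varphi\in W^{1,s}(\Omega_{r})$, and $u$ minimizes $\int_{\Omega_r}F(Dv)\,dx$ in $\varphi+W^{1,2}_{0}(\Omega_{r})$, then
	\begin{align*}
		\norm{Du}_{L^{s}(\Omega_{r})}\leqslant c(s,r)\big(1+\norm{D\varphi}_{L^{s}(\Omega_{r})}\big).
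	\end{align*}
\end{lem}

\begin{proof}
	For a unit vector $e$, convexity gives $DF(\xi)\cdot e\leqslant\frac{1}{10}(F(\xi+10e)-F(\xi))\leqslant\xi\cdot e+11$. The Euler--Lagrange equation can be written as
	\[
		\Delta(u-\varphi)=\dv\big(Du-DF(Du)-D\varphi\big).
	\]
	Odd reflections of $u-\varphi$ across the faces of the box turn this into an equation on a torus, and the Calder\'on--Zygmund estimate gives the claim.
\end{proof}

The second lemma is a case of the fine approximation of convex functions studied by Azagra \cite{Az}. We include a proof along the same lines. It uses Whitney's theorem \cite{Wh}: given $f\in C^{2}(\R^{3})$ and a continuous function $\eta>0$, there is a real analytic $\tilde f$ with $|D^{i}(f-\tilde f)|\leqslant\eta$ for $i=0,1,2$.

\begin{lem}
	\label{lem:fine}
	Let $F_{0}:\R^{3}\to[0,\infty)$ be convex and even in each variable, with $F_{0}(\xi)\to\infty$ as $|\xi|\to\infty$. Let $\eta:\R^{3}\to(0,\infty)$ be continuous. Then there is a real analytic $F$, even in each variable, such that $D^{2}F>0$ and $|F-F_{0}|\leqslant\eta$.
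\end{lem}

\begin{proof}
	After decreasing $\eta$ we may assume that it is even in each variable. Put $\omega(s):=s+\sum_{j\geqslant0}a_{j}(j-s)_{+}$. Here the $a_{j}>0$ are so small that $\omega$ is increasing, $\omega(F_{0})-F_{0}\leqslant\eta/4$, and $a_{j}\leqslant\eta/4$ on the compact set $\{F_{0}\leqslant j+1\}$. Let $\omega_{j}$ be the affine function equal to $\omega$ on $[j-1,j]$, so that $\omega_{j+1}(s)-\omega_{j}(s)=a_{j}(s-j)$. By mollifying and adding a small multiple of $|\xi|^{2}$, we find smooth $f_{j}$ with
	\[
		D^{2}f_{j}>0,\qquad |f_{j}-\omega_{j}(F_{0})|\leqslant\tfrac{1}{16}\min_{i\leqslant j}a_{i}\quad\text{on }\{F_{0}\leqslant j+1\}.
	\]
	Let $\vartheta_{j}$ be smooth and convex with $\vartheta_{j}(s)=|s|$ for $|s|\geqslant a_{j}/8$. On $\{|F_{0}-j|<3/4\}$ define
	\[
		f:=\tfrac12(f_{j}+f_{j+1})+\tfrac12\vartheta_{j}(f_{j+1}-f_{j}).
	\]
	This equals $f_{j}$ where $F_{0}\leqslant j-1/4$ and $f_{j+1}$ where $F_{0}\geqslant j+1/4$. Hence the definitions agree on overlaps. The function $f$ is smooth and $|f-F_{0}|\leqslant\eta/2$. Moreover $D^{2}f>0$, since $|\vartheta_{j}'|\leqslant1$ and $\vartheta_{j}''\geqslant0$. It remains to apply Whitney's theorem and to average over the coordinate reflections.
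\end{proof}

\section{Barriers}
\label{sec3}

We first explain the mechanism, writing $y=(y_{1},y_{2},t)$. The gradient of $y_{1}y_{2}+\frac12ty_{1}^{2}$ lies on the surface $\xi_{3}=\frac12\xi_{2}^{2}$, where the parameter $\varrho$ in \eqref{subdiff} is free. If $\varrho$ is a function of $z=y_{2}+ty_{1}$ and $t$, the Euler--Lagrange equation of $H_{h,1}$ reduces to $\varrho_{t}=th''(z)$. So where $h''$ is large, $\varrho$ can fall from $1$ to $0$ and return to $1$ within a short interval of $t$. While $\varrho=0$, the derivative in $t$ is free to increase. We now turn this into an exact subsolution.

Fix $\kappa\in(0,1]$ and $\tau\in(0,1/100]$. Let $h\in C^{1,1}(\R)$ be even, with $h(0)=0$, $h''(a)=2$ for $|a|<1$ and $h''(a)=\kappa$ for $|a|>1$. Set
\begin{align*}
	J(a):=(1-|a|)_{+}^{2}(1+2|a|),\qquad \chi(t):=\max\{-1,\min\{t/\tau-1,1\}\}.
\end{align*}
Then $J\in C^{1,1}(\R)$, $\max\{0,1-3a^{2}\}\leqslant J\leqslant1$, and $J''(a)=12|a|-6$ for $|a|<1$. For $|a|<1$ let $T_{\pm}(a)$ be the positive roots of
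\begin{align}
	\label{T}
	T_{-}^{2}+J''(a)T_{-}=1,\qquad T_{+}^{2}+J''(a)T_{+}=1+4\tau^{2}.
\end{align}
The quadratic formula gives
\begin{align}
	\label{Tb}
	\tfrac17\leqslant T_{-}\leqslant T_{+}\leqslant T_{-}+2\tau\leqslant7,\qquad
	2\leqslant 2T_{\pm}+J''\leqslant7,\qquad
	\frac{dT_{\pm}}{d|a|}=-\frac{12T_{\pm}}{2T_{\pm}+J''}\leqslant-\tfrac15 .
\end{align}
Let $G:=\{(a,t):|a|<1,\ -T_{-}(a)<t<T_{+}(a)\}$. Define functions $R(a,t)$ and $Q(a,t)$, even in $a$, by
\begin{align}
	\label{RQ}
	R(0,t)=R_{a}(0,t)=0,\qquad R_{aa}=\big(\chi(t)J''(a)+th''(a)\big)\mathbf{1}_{\R^{2}\setminus G},\qquad Q:=\chi J-R.
\end{align}
Finally, as in the Hopf--Lax formula, put
\begin{align*}
	\mathcal{U}(y,v):=y_{1}y_{2}+Q(y_{2}+tv,t)+t\big(vy_{1}-\tfrac12v^{2}\big),\qquad v\in\R.
\end{align*}

\begin{lem}[The profile]
	\label{lem:profile}
	The following statements hold.
	\begin{description}
		\item[(P1)] $Q$ and $Q_{a}$ are locally Lipschitz, $R=0$ in $G\cup\{t=0\}$, and
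		\[
			|Q_{a}|\leqslant c(1+|t|)(1+\kappa|a|),\qquad \tfrac{\kappa}{2}(|a|-1)_{+}^{2}\leqslant R_{t}\leqslant c|a|+\tfrac{\kappa}{2}a^{2}.
		\]
		\item[(P2)] $Q(a,\tau+s)+Q(a,\tau-s)\leqslant0$ for all $a\in\R$ and $s\geqslant0$.
		\item[(P3)] For each $y\in\R^{3}$ the equation $v=y_{1}+Q_{a}(y_{2}+tv,t)$ has a unique solution $v=v(y)$, and $a=a(y):=y_{2}+tv$ satisfies $|a|\leqslant50|y_{2}+ty_{1}|$. The function $U(y):=\mathcal{U}(y,v(y))$ is locally Lipschitz, equals $\min_{v}\mathcal{U}(y,v)$ when $t\leqslant0$, and
		\[
			DU=\big(a,\ v,\ \tfrac12v^{2}+Q_{t}(a,t)\big)\quad\text{a.e.}
		\]
		\item[(P4)] There is a measurable $\varrho:\R^{3}\to[0,1]$, equal to $1$ where $(a,t)\notin G$, such that $\Sigma:=(h'(a),\varrho v,1-\varrho)$ satisfies $\Sigma\in\partial H_{h,1}(DU)$ a.e. and $\dv\Sigma\geqslant0$ in $\R^{3}$.
	\end{description}
\end{lem}

\begin{proof}
	\textbf{Step 1: Proof of (P1) and (P2).} For $|a|>1$ we have $R_{aa}=\kappa t$. For $|a|<1$,
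	\begin{align}
		\label{Raa}
		R_{aa}=
		\begin{cases}
			2t+J''&\text{if }t\geqslant T_{+},\\
			0&\text{if }-T_{-}<t<T_{+},\\
			2t-J''&\text{if }t\leqslant-T_{-}.
		\end{cases}
	\end{align}
	For fixed $t$, the section of $G$ is empty or an interval centered at $0$. Hence $R=0$ in $G$, and clearly $R(\cdot,0)=0$. By \eqref{Tb}, the function \eqref{Raa} is nondecreasing in $t$, with slope at most $2$ and two jumps of size at most $7$. The set of $a\in(0,1)$ for which a jump occurs in $[t,t']$ has measure at most $10(t'-t)$. Therefore, for $a\geqslant0$ and $t<t'$,
	\[
		\kappa(a-1)_{+}\leqslant\frac{R_{a}(a,t')-R_{a}(a,t)}{t'-t}\leqslant c+\kappa a.
	\]
	Also $|Q_{aa}|\leqslant6+2|t|$ for $|a|<1$, and $|Q_{aa}|=\kappa|t|$ for $|a|>1$. Integration in $a$ gives (P1).

	Since $\chi(\tau+s)+\chi(\tau-s)=0$, (P2) follows once we know that $R_{aa}(a,\tau+s)+R_{aa}(a,\tau-s)\geqslant0$. For $|a|>1$ this sum is $2\kappa\tau$. For $|a|<1$ the first term is nonnegative, and the second vanishes unless $s-\tau\geqslant T_{-}$. In that case $s+\tau\geqslant T_{+}$, and the sum is $4\tau$.

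	\textbf{Step 2: Proof of (P3).} Let $Z(a,t):=a-tQ_{a}(a,t)$. Outside $G$ we have $Z_{a}=1+t^{2}h''\geqslant1$. In $G$ we have $Z_{a}=1-t\chi J''$. This is at least $1-12\tau$ if $0\leqslant t\leqslant2\tau$. Otherwise it equals $1-|t|J''$, which by \eqref{T} is at least $\min\{1,T_{-}^{2},T_{+}^{2}-4\tau^{2}\}$. Thus $Z_{a}\geqslant1/50$ a.e.

	The equation for $v$, together with $a=y_{2}+tv$, is equivalent to
	\[
		Z(a,t)=y_{2}+ty_{1},\qquad v=y_{1}+Q_{a}(a,t).
	\]
	This system is uniquely solvable, and the bound on $a$ follows from $Z(0,t)=0$. The change of variables $(y_{1},a,t)\mapsto y$ is locally bi-Lipschitz, with Jacobian $Z_{a}$. So $U$ is locally Lipschitz and the chain rule applies a.e. We have
	\begin{align}
		\label{Uv}
		\partial_{v}\mathcal{U}=t\big(y_{1}+Q_{a}(y_{2}+tv,t)-v\big),\qquad \partial_{v}^{2}\mathcal{U}=-tZ_{a}.
	\end{align}
	Hence $v(y)$ is a critical point of $\mathcal{U}(y,\cdot)$, and it is a minimum point if $t\leqslant0$. Differentiating $\mathcal{U}$ in $y$ at fixed $v$ gives the formula for $DU$.

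	\textbf{Step 3: Proof of (P4).} Let $m(t):=t^{2}$ for $t\leqslant0$ and $m(t):=(t^{2}-4\tau^{2})_{+}$ for $t\geqslant0$. Put $\varrho:=m/Z_{a}$ in $G$ and $\varrho:=1$ elsewhere. By \eqref{T}, the function
	\[
		\nu:=(1-\varrho)Z_{a}=1-t\chi J''-m
	\]
	is nonnegative in $G$ and tends to $0$ at $t=T_{+}$ and at $t=-T_{-}$. In particular $0\leqslant\varrho\leqslant1$.

	Outside $G$ we have $\chi'J=0$, so $Q_{t}=-R_{t}\leqslant0$. In $G$ we have $Q_{t}=\chi'J$. This vanishes unless $0\leqslant t\leqslant2\tau$, and there $Q_{t}\geqslant0$ and $\varrho=0$. By \eqref{subdiff}, $\Sigma\in\partial H_{h,1}(DU)$ a.e.

	To compute the divergence, write $\Sigma=\Sigma'+\Sigma''$ with
	\[
		\Sigma':=(h'(a),v,0),\qquad\Sigma'':=(1-\varrho)(0,-v,1).
	\]
	Let $0\leqslant\psi\in C_{c}^{\infty}(\R^{3})$, and let $\tilde\psi$ denote $\psi$ in the variables $(y_{1},a,t)$. Integrals over $\R\times G$ are taken in these variables. The field $\Sigma'$ is locally Lipschitz. Since $\partial_{1}a=t/Z_{a}$ and $\partial_{2}a=1/Z_{a}$, its divergence is $(th''+Q_{aa})/Z_{a}$. By \eqref{RQ},
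	\begin{align}
		\label{div1}
		\int\Sigma'\cdot D\psi\,dy=-\int_{\R\times G}(2t+\chi J'')\tilde\psi .
	\end{align}
	From $y_{2}=a-t(y_{1}+Q_{a})$ we get $\tilde\psi_{a}=Z_{a}\partial_{2}\psi$ and $\tilde\psi_{t}=\partial_{3}\psi-(v+tQ_{at})\partial_{2}\psi$. In $G$ we have $Q_{at}=\chi'J'$, and $\nu=Z_{a}$ wherever $\chi'\neq0$. Therefore
	\begin{align}
		\label{div2}
		\int\Sigma''\cdot D\psi\,dy
		=\int_{\R\times G}\big(\nu\tilde\psi_{t}+t\chi'J'\tilde\psi_{a}\big)
		=-\int_{\R\times G}(\nu_{t}+t\chi'J'')\tilde\psi
		=\int_{\R\times G}(\chi J''+m')\tilde\psi .
	\end{align}
	No boundary terms appear. Indeed, $\nu$ is Lipschitz in $t$ and vanishes at $t=\pm T_{\pm}$, the rectangle $(-1,1)\times[0,2\tau]$ lies in $G$, and $J'(\pm1)=0$. Since $m'\leqslant2t$ a.e., the sum of \eqref{div1} and \eqref{div2} is nonpositive. This proves (P4).
\end{proof}

We next rescale the profile and bend it down near the lateral boundary. The resulting barrier lies below $P_{0}$ on $\Gamma_{r}$ and is close to $P_{1}$ near the axis.

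\begin{lem}[Increase of the slope]
	\label{lem:barrier}
	Let $(g,K,r)$ be in the small regime and let $0<\mu\leqslant\varepsilon_{0}$. Then there are a triple $(\tilde g,\tilde K,\tilde r)$ in the small regime and a number $\beta\in(0,\mu]$, with $\tilde r\leqslant r/100$ and $|\tilde g'-g'|\leqslant2\mu$, and there is an $H_{\tilde g,\beta}$-subsolution $b$ on $\overline{\Omega}_{r}$ such that
	\begin{description}
		\item[(B1)] $Db\in E_{0}$ a.e.;
		\item[(B2)] $b\leqslant P_{0}+r/50$ in $\overline{\Omega}_{r}$, and $b\leqslant P_{0}-r/8$ on $\Gamma_{r}$;
		\item[(B3)] $P_{1}-\tilde r/12\leqslant b\leqslant P_{1}-\tilde r/25$ in $\overline{\Omega}_{\tilde r}$;
		\item[(B4)] $b\leqslant b^{\sharp}$ in $\overline{\Omega}_{r}$.
	\end{description}
\end{lem}

\begin{proof}
	The construction depends on a parameter $\lambda>0$, and all assertions below hold for $\lambda$ small enough. Constants in $O(\cdot)$ may depend on $K,r,\mu$, but not on $\lambda$. Set
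	\begin{align*}
		d:=\frac{r}{1000},\qquad \kappa:=\frac{K\lambda}{\mu},\qquad \tau:=2\lambda\mu,\qquad \beta:=\frac{\lambda}{\mu d^{2}},\qquad \tilde K:=\frac{2\mu}{\lambda},\qquad \tilde r:=2\lambda\mu d.
	\end{align*}
	Let $\tilde g\in C^{1,1}(\R)$ be even, with $\tilde g(0)=0$, $\tilde g''=\tilde K$ on $(-\lambda,\lambda)$, and $\tilde g''=g''$ elsewhere. We have $\tilde K\geqslant K$, $3\tilde r<\lambda$ and $\tilde K\tilde r^{2}=O(\lambda)$. Thus the new triple is in the small regime, and the bounds on $\beta$, $\tilde r$ and $\tilde g'-g'$ hold. Note that $\tilde g(\xi_{1})=\lambda\mu h(\xi_{1}/\lambda)$ for $|\xi_{1}|\leqslant3r$.

	\textbf{Step 1: Rescaling.} For $x\in\overline{\Omega}_{r}$ define
	\begin{align*}
		y=(y_{1},y_{2},t):=\Big(\frac{x_{1}}{\mu d},\ \frac{x_{2}}{\lambda},\ \frac{x_{3}}{d}+\tau\Big),\qquad w(x):=\lambda\mu d\,U(y)=\frac{\tilde r}{2}\,U(y).
	\end{align*}
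	Then $|t|\leqslant1001$, and $\kappa|a|=O(1)$ by (P3). Hence $v=O(1)$ by (P1), and $a=y_{2}+O(1)$. By (P3),
	\begin{align}
		\label{Dw}
		\partial_{1}w=\lambda a=x_{2}+O(\lambda),\qquad
		\partial_{2}w=\mu dv=x_{1}+\mu dQ_{a},\qquad
		\partial_{3}w=\tfrac{\beta}{2}(\partial_{2}w)^{2}+\lambda\mu(\chi'J-R_{t}).
	\end{align}
	In particular $\lambda|a|\leqslant2r$. For all $(a,t)$ with $\lambda|a|\leqslant2r$ and $|t|\leqslant1001$, (P1) gives
	\begin{align}
		\label{eps0}
		\mu d|Q_{a}|+\lambda\mu R_{t}\leqslant c(\mu+Kr^{2})\leqslant2c\,\varepsilon_{0}\leqslant10^{-3}.
	\end{align}
	Here $c$ is absolute, and the last inequality fixes $\varepsilon_{0}$. Since $R(a,0)=0$, it follows that
	\begin{align}
		\label{wsize}
		|w-x_{1}x_{2}|\leqslant\lambda\mu d|R|+O(\lambda)\leqslant2d.
	\end{align}
	The field
	\[
		\sigma(x):=\big(\mu\Sigma_{1},\tfrac{\lambda}{d}\Sigma_{2},\Sigma_{3}\big)(y)=\big(\tilde g'(\partial_{1}w),\,\beta\varrho\,\partial_{2}w,\,1-\varrho\big)
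	\]
	belongs to $\partial H_{\tilde g,\beta}(Dw)$ a.e., and $\dv_{x}\sigma=d^{-1}\dv_{y}\Sigma\geqslant0$.

	\textbf{Step 2: Bending.} Write $e:=|x_{2}|-r/2$ and
	\[
		\Lambda_{0}:=4r^{-3}(2-x_{1}^{2})(e^{4}+36\beta^{2}).
	\]
	Since $K\geqslant1$, for $x_{2}\neq0$ we have
	\[
		K\partial_{1}^{2}\Lambda_{0}+\beta\partial_{2}^{2}\Lambda_{0}\leqslant-8r^{-3}(e^{2}-6\beta)^{2}\leqslant0.
	\]
	Let $\Lambda:=\Lambda_{0}$ for $|x_{2}|\geqslant r/2$, and $\Lambda:=\min\{\Lambda_{0},400\beta^{2}r^{-3}\}$ for $|x_{2}|\leqslant r/2$. Then $\Lambda=\Lambda_{0}$ near $|x_{2}|=r/2$, and $\Lambda=400\beta^{2}r^{-3}=O(\lambda^{2})$ for $|x_{2}|\leqslant r/3$. A minimum of supersolutions is a supersolution, so $K\partial_{1}^{2}\Lambda+\beta\partial_{2}^{2}\Lambda\leqslant0$ in distributions in $\Omega_{r}$. For $r/3\leqslant|x_{2}|\leqslant r$ we have $|e|\leqslant|x_{2}|/2$, and therefore
	\begin{align}
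		\label{DL}
		|\partial_{1}\Lambda|\leqslant\tfrac12|x_{2}|+O(\lambda^{2}),\qquad|\partial_{2}\Lambda|\leqslant4.
	\end{align}
	Define
	\begin{align*}
		b:=w-\tfrac34(x_{3}-8d)_{+}-\Lambda-\frac{\tilde r}{16},\qquad
		\sigma^{b}:=\sigma-(K\partial_{1}\Lambda,\ \beta\partial_{2}\Lambda,\ 0).
	\end{align*}
	Then $\dv\sigma^{b}\geqslant0$. We check that $\sigma^{b}\in\partial H_{\tilde g,\beta}(Db)$ a.e.

	If $|x_{2}|<r/3$ and $x_{3}<8d$, then $Db=Dw$ and $\sigma^{b}=\sigma$. If $|x_{2}|<r/3$ and $x_{3}>8d$, then $t>7$ and so $\varrho=1$. Here $\sigma^{b}=\sigma$, and $Db$ differs from $Dw$ only by a smaller third component, so the first case of \eqref{subdiff} applies.

	Finally, let $|x_{2}|>r/3$. Then $|a|>1$, so $\varrho=1$ and $J(a)=0$. By \eqref{Dw} and the lower bound in (P1),
	\[
		\partial_{3}b\leqslant\partial_{3}w\leqslant O(\lambda)-\tfrac{K}{2}(\lambda|a|-\lambda)^{2}<0 .
	\]
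	By \eqref{Dw} and \eqref{DL}, the segment from $\partial_{1}w$ to $\partial_{1}b$ lies in $\{\lambda<|\xi_{1}|<3r\}$, where $\tilde g''=K$. Hence $\sigma^{b}=(\tilde g'(\partial_{1}b),\beta\partial_{2}b,0)$, and the first case of \eqref{subdiff} applies again. So $b$ is a subsolution.

	\textbf{Step 3: Proof of (B1)--(B3).} Since $0\leqslant\lambda\mu\chi'J\leqslant1/2$, (B1) follows from \eqref{Dw}, \eqref{eps0} and \eqref{DL}. By \eqref{wsize},
	\[
		b-P_{0}\leqslant2d+\tfrac12x_{3}-\tfrac34(x_{3}-8d)_{+}-\Lambda .
	\]
	The right side is at most $6d$ everywhere. It is at most $8d-r/4$ if $|x_{3}|=r$. The same bound holds if $|x_{2}|=r$, since then $\Lambda\geqslant r/4$. This gives (B2).

	In $\overline{\Omega}_{\tilde r}$ we have $0\leqslant t\leqslant2\tau$, $\chi(t)=x_{3}/\tilde r$, and $|a|\leqslant2\mu d+O(\lambda)\leqslant1/100$. Thus $R=0$ and $w=x_{1}x_{2}+\frac12x_{3}J(a)+O(\lambda^{2})$. Since $|1-J(a)|\leqslant3a^{2}$, we get $|b-P_{1}+\tilde r/16|\leqslant\tilde r/100$. This gives (B3).

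	\textbf{Step 4: Proof of (B4).} We must show that $b(x)+b(\bar x)\leqslant0$, where $\bar x:=(x_{1},-x_{2},-x_{3})$. We may assume that $s:=x_{3}/d\geqslant0$. The points $x$ and $\bar x$ correspond to $y=(y_{1},y_{2},\tau+s)$ and $\bar y=(y_{1},-y_{2},\tau-s)$. Let $v=v(y)$ and $a=a(y)$. Then
	\[
		U(\bar y)\leqslant\mathcal{U}(\bar y,v)+O(\lambda).
	\]
	For $s\geqslant\tau$ this is the minimum property in (P3). For $s<\tau$ it follows from \eqref{Uv}, because $v$ and $v(\bar y)$ are $O(1)$. Since $Q$ is even in $a$, (P1) and (P2) give
	\[
		U(y)+\mathcal{U}(\bar y,v)=Q(a,\tau+s)+Q(a-2\tau v,\tau-s)+2\tau\big(vy_{1}-\tfrac12v^{2}\big)\leqslant O(\lambda).
	\]
	Hence $b(x)+b(\bar x)\leqslant\tilde r\,O(\lambda)-\tilde r/8\leqslant0$.
\end{proof}

\section{Approximation}
\label{sec4}

The next lemma transfers a barrier from the model to any convex integrand that is close to it on $E$. The behavior of the integrand outside $E$ plays no role. This allows us to treat each slope separately.

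\begin{lem}
	\label{lem:AL}
	For all $M,\omega>0$ there is $\delta\equiv\delta(M,\omega)>0$ with the following property. Let $r\leqslant1$, let $F$ and $H-\frac12\xi_{1}^{2}$ be convex functions on $\R^{3}$, and suppose that
	\[
		|F-H|\leqslant\delta\quad\text{on }E.
	\]
	Let $b$ be an $H$-subsolution on $\overline{\Omega}_{r}$ with $Db\in E_{0}$ a.e. Let $u\in W^{1,2}(\Omega_{r})$ have finite energy, minimize $\int_{\Omega_{r}}F(Dv)\,dx$ in $u+W^{1,2}_{0}(\Omega_{r})$, and satisfy
	\[
		\norm{Du}_{L^{1}(\Omega_{r})}+[u]_{C^{0,1/4}(\overline{\Omega}_{r})}\leqslant M,\qquad u\geqslant b\ \text{ on }\partial\Omega_{r}.
	\]
	Then $u\geqslant b-\omega$ in $\overline{\Omega}_{r}$.
\end{lem}

\begin{proof}
	Let $\psi:=(b-u)_{+}\in W^{1,2}_{0}(\Omega_{r})$, $A:=\{\psi>0\}$ and $\zeta:=Du-Db$. Let $\sigma$ be the field associated with $b$, and set
	\[
		W_{x}(\xi):=F(Db(x)+\xi)-F(Db(x))-\sigma(x)\cdot\xi .
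	\]
	Comparison of $u$ with $u+\psi$ gives $\int_{A}F(Du)\leqslant\int_{A}F(Db)$. Also $\int_{A}\sigma\cdot\zeta=-\int\sigma\cdot D\psi\geqslant0$. Hence $\int_{A}W_{x}(\zeta)\,dx\leqslant0$.

	The function $W_{x}$ is convex and $W_{x}(0)=0$. Since $H-\frac12\xi_{1}^{2}$ is convex and $\sigma\in\partial H(Db)$, we have $W_{x}(\xi)\geqslant\frac12\xi_{1}^{2}-2\delta$ for $|\xi|\leqslant1/10$. With $N:=1+10|\zeta|$, this yields
	\[
		W_{x}(\zeta)\geqslant NW_{x}(\zeta/N)\geqslant\frac{\zeta_{1}^{2}}{2N}-2\delta N .
	\]
	Therefore $\int_{A}\zeta_{1}^{2}/N\leqslant4\delta\int_{A}N$. By integration in $x_{1}$ and the Cauchy--Schwarz inequality,
	\[
		\int\psi\,dx\leqslant\int|\partial_{1}\psi|\,dx=\int_{A}|\zeta_{1}|\,dx\leqslant2\sqrt{\delta}\int_{A}N\,dx\leqslant c(1+M)\sqrt{\delta}.
	\]
	Extended by zero, $\psi$ satisfies $[\psi]_{C^{0,1/4}(\R^{3})}\leqslant c(1+M)$. If $\psi(x_{0})>\omega$, then $\psi\geqslant\omega/2$ on a ball whose radius depends only on $M$ and $\omega$. This contradicts the last display when $\delta(M,\omega)$ is small.
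\end{proof}

\section{Proof of Theorem \ref{thm:main}}
\label{sec5}

We work in $\R^{3}$ until the last step. Let $r_{1}:=\sqrt{\varepsilon_{0}}$ and $\Omega:=\Omega_{r_{1}}$.

\textbf{Step 1: An a priori constant.} Consider any radii with $0<r_{k+1}\leqslant r_{k}/100$, and any $\varphi\in W^{1,2}(\Omega)$ with
\begin{align}
	\label{data}
	|D\varphi|\leqslant k+7\quad\text{a.e. in }\Omega_{r_{k}}\setminus\Omega_{r_{k+1}},\qquad k\geqslant1.
\end{align}
Then $\norm{D\varphi}_{L^{s}(\Omega)}\leqslant c(s)$ for every $s<\infty$. Let $F$ be as in Lemma \ref{lem:CZ}, and let $u$ be a minimizer with boundary values $\varphi$. By that lemma and Morrey's inequality, $u\in W^{1,s}(\Omega)$ for all $s<\infty$, and
\begin{align}
	\label{M0}
	\norm{Du}_{L^{1}(\Omega)}+[u]_{C^{0,1/4}(\overline{\Omega})}\leqslant M_{0}
\end{align}
with an absolute constant $M_{0}$.

\textbf{Step 2: The sequence of barriers.} Let $g_{1}(\xi_{1}):=\frac12\xi_{1}^{2}$ and $K_{1}:=1$. Then $(g_{1},K_{1},r_{1})$ is in the small regime. Suppose that $(g_{k},K_{k},r_{k})$ and $\delta_{1},\dots,\delta_{k-1}$ have been chosen. We apply Lemma \ref{lem:barrier} with
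\begin{align}
	\label{mu}
	\mu_{k}:=\frac{2^{-k}}{250}\min\{\varepsilon_{0},\delta_{1},\dots,\delta_{k-1}\}.
\end{align}
This gives a triple $(g_{k+1},K_{k+1},r_{k+1})$, a number $\beta_{k}\leqslant\mu_{k}$, and a subsolution $b_{k}$ on $\overline{\Omega}_{r_{k}}$ for $H_{k}:=H_{g_{k+1},\beta_{k}}$. With $\delta(\cdot,\cdot)$ from Lemma \ref{lem:AL}, we then set
\begin{align*}
	\delta_{k}:=\delta\big(M_{0}+10k,\ r_{k+1}/24\big).
\end{align*}
The functions $w_{k}:=b_{k}+kx_{3}$ satisfy $|Dw_{k}|\leqslant k+7$, $w_{k}\leqslant w_{k}^{\sharp}$, and
\begin{gather}
	\label{w1}
	w_{k}\leqslant P_{k}+\frac{r_{k}}{50}\ \text{ in }\overline{\Omega}_{r_{k}},\qquad w_{k}\leqslant P_{k}-\frac{r_{k}}{8}\ \text{ on }\Gamma_{r_{k}},\\
	\label{w2}
	P_{k+1}-\frac{r_{k+1}}{12}\leqslant w_{k}\leqslant P_{k+1}-\frac{r_{k+1}}{25}\ \text{ in }\overline{\Omega}_{r_{k+1}}.
\end{gather}

\textbf{Step 3: The boundary values.} For $j>k$, \eqref{w1} and \eqref{w2} give, in $\overline{\Omega}_{r_{j}}$,
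\[
	w_{j}\leqslant P_{k+1}+(j-k-1)r_{j}+\frac{r_{j}}{50}\leqslant P_{k+1}+\frac{r_{k+1}}{25}\leqslant w_{k}^{\sharp}.
\]
Applying $\sharp$, we also get $w_{k}\leqslant w_{j}^{\sharp}$. Hence $w_{j}\leqslant w_{k}^{\sharp}$ on the common domain for all $j,k\geqslant 1$.

Let $\psi_{1}:=w_{1}$. Let $\psi_{k+1}:=\max\{\psi_{k},w_{k+1}\}$ in $\overline{\Omega}_{r_{k+1}}$, and $\psi_{k+1}:=\psi_{k}$ in the rest of $\overline{\Omega}$. On $\Gamma_{r_{k+1}}$ we have $w_{k+1}<w_{k}\leqslant\psi_{k}$. Thus each $\psi_{k}$ is Lipschitz and satisfies \eqref{data}. The sequence is nondecreasing and bounded in $W^{1,4}(\Omega)$, so it converges uniformly to a function $\psi\in W^{1,4}(\Omega)$ satisfying \eqref{data}. We have just shown that $\psi\leqslant\psi^{\sharp}$. Hence $\varphi:=\frac12(\psi+\psi^{\sharp})$ satisfies \eqref{data} and
\begin{align}
	\label{phi}
	\varphi^{\sharp}=\varphi,\qquad\varphi\geqslant w_{k}\ \text{ in }\overline{\Omega}_{r_{k}}\text{ for every }k.
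\end{align}

\textbf{Step 4: The integrand.} By \eqref{mu}, the functions $g_{k}$ converge to an even convex function $g\in C^{1}(\R)$ with $g(0)=0$. On $[-1,1]$ it satisfies $|g'|\leqslant2$ and $|g-g_{k+1}|\leqslant\delta_{k}/4$. Let $\hat g$ be the extension of $g|_{[-1,1]}$ by its tangent lines at $\pm1$. Define
\begin{gather*}
	\gamma(s):=\max\big\{\hat g(s),\tfrac12s^{2}-1\big\},\qquad
	\theta_{j}(s):=\max\big\{\tfrac{\beta_{j}}{2}s^{2},\tfrac12s^{2}-25\big\},\qquad
	l_{j}(s):=\big(j+\tfrac12\big)s-\tfrac12j(j+1),\\
	F_{0}(\xi):=\gamma(\xi_{1})+\max_{j\geqslant0}\big\{\theta_{j+1}(\xi_{2})+l_{j}(|\xi_{3}|)\big\}.
\end{gather*}
The function $F_{0}$ is convex, nonnegative and even in each variable. We have $0\leqslant\hat g(s)\leqslant2|s|$, and $l_{j}$ is the chord of $s^{2}/2$ over $[j,j+1]$. It follows that $|F_{0}-\frac12|\xi|^{2}|\leqslant28$.

Let $k\geqslant1$ and $\xi\in E$. Then $\gamma(\xi_{1})=g(\xi_{1})$, and $0\leqslant\theta_{j}(\xi_{2})=\frac{\beta_{j}}{2}\xi_{2}^{2}<\frac{1}{10}$ for all $j$. Since $l_{j}(s)-l_{j-1}(s)=s-j$, only $j=k-1$ and $j=k$ can attain the maximum at $\xi+ke_{3}$. Thus
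\[
	F_{0}(\xi+ke_{3})-l_{k-1}(\xi_{3}+k)=g(\xi_{1})+\max\Big\{\tfrac{\beta_{k}}{2}\xi_{2}^{2},\ \tfrac{\beta_{k+1}}{2}\xi_{2}^{2}+\xi_{3}\Big\}.
\]
This differs from $H_{k}(\xi)$ by at most $\delta_{k}/4+25\beta_{k+1}\leqslant\delta_{k}/2$.

The compact sets $E+ke_{3}$ form a locally finite family. We may therefore apply Lemma \ref{lem:fine} with $\eta\leqslant1$ and $\eta\leqslant\delta_{k}/2$ on $E+ke_{3}$. We obtain a real analytic $F$, even in each variable, with $D^{2}F>0$, $|F-\frac12|\xi|^{2}|\leqslant30$, and
\begin{align}
	\label{Fk}
	|F_{k}-H_{k}|\leqslant\delta_{k}\ \text{ on }E\text{ for all }k\geqslant1,\qquad\text{where }F_{k}(\xi):=F(\xi+ke_{3})-l_{k-1}(\xi_{3}+k).
\end{align}

\textbf{Step 5: Induction.} Let $u$ be the unique minimizer of $\int_{\Omega}F(Dv)\,dx$ in $\varphi+W^{1,2}_{0}(\Omega)$. It is continuous on $\overline{\Omega}$ and satisfies \eqref{M0}. We claim that for every $k\geqslant1$:
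\begin{description}
	\item[(E1)] $u\geqslant w_{k}$ on $\partial\Omega_{r_{k}}$;
	\item[(E2)] $u\geqslant P_{k+1}-r_{k+1}/8$ in $\overline{\Omega}_{r_{k+1}}$.
\end{description}
For $k=1$, (E1) follows from \eqref{phi}. Assume (E1) for some $k$. The function $u-kx_{3}$ is a minimizer for the shifted integrand $F_{k}$ in $\Omega_{r_{k}}$, and it lies above $b_{k}$ on the boundary. By \eqref{M0}, it satisfies the bound of Lemma \ref{lem:AL} with $M=M_{0}+10k$. Moreover, $H_{k}-\frac12\xi_{1}^{2}$ is convex. By \eqref{Fk}, that lemma gives $u\geqslant w_{k}-r_{k+1}/24$ in $\overline{\Omega}_{r_{k}}$. Together with \eqref{w2}, this proves (E2).

By (E2) and \eqref{w1}, $u\geqslant w_{k+1}$ on $\Gamma_{r_{k+1}}$. On the two remaining faces $x_{1}=\pm1$ we have $u=\varphi\geqslant w_{k+1}$. This is (E1) for $k+1$, and the claim follows.

\textbf{Step 6: Conclusion.} Since $F$ is even in $\xi_{1}$ and $\varphi^{\sharp}=\varphi$, the function $u^{\sharp}$ is a minimizer with the same boundary values as $u$. Hence $u^{\sharp}=u$, and $u(x_{1},0,0)=0$. By (E2),
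\[
	\frac{u(x_{1},0,r_{k+1})-u(x_{1},0,0)}{r_{k+1}}\geqslant k\qquad\text{for all }|x_{1}|<1\text{ and }k\geqslant1.
\]
So $u$ is not Lipschitz near any point of the axis, and $Du$ is not essentially bounded there.

Now replace $F$ by $\vartheta^{2}(F(\xi/\vartheta)-F(0))$, and $u$ by $\vartheta u(r_{1}x)/r_{1}$, whose domain contains $B_{1}$. By Lemma \ref{lem:CZ}, \eqref{close} holds when $60\vartheta^{2}+11\vartheta\leqslant\varepsilon$. By evenness, $DF(0)=0$. This proves the theorem for $n=3$.

For $n>3$ we add $\frac12(\xi_{4}^{2}+\dots+\xi_{n}^{2})$ to $F$ and let $u$ be independent of $x_{4},\dots,x_{n}$. Then $u$ solves the Euler--Lagrange equation, so it is a local minimizer by convexity. \qed

\section{Proof of Theorem \ref{thm:plane}}
\label{sec6}

By translation and scaling we may assume that the ball is $B_{8}$. We may also increase $q$ so that $q\geqslant2$. In this section all constants depend only on $p,q,L$ and $\mathcal{E}$.

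\textbf{Step 1: Regularization.} Let $\varphi_{j}$ be mollifications of $u$. Then $\varphi_{j}\to u$ in $W^{1,p}(B_{8})$, and $\limsup_{j}\int_{B_{8}}F(D\varphi_{j})\leqslant\int_{B_{8}}F(Du)$ by Jensen's inequality. Let $F_{j}$ be the sum of $\eta_{j}|\xi|^{2}$ and a radial mollification of $F$ at scale $\eta_{j}\in(0,1)$. We take $\eta_{j}$ so small that $\int_{B_{8}}F_{j}(D\varphi_{j})\leqslant\int_{B_{8}}F(D\varphi_{j})+1/j$. Then $D^{2}F_{j}>0$ and $F\leqslant F_{j}\leqslant c(1+|\xi|^{q})$.

Smooth data on a ball satisfy the bounded slope condition. By the classical theory \cite{Gs}, $\int_{B_{8}}F_{j}(Dv)\,dx$ has a minimizer $u_{j}$ among Lipschitz functions equal to $\varphi_{j}$ on $\partial B_{8}$, and $u_{j}\in C^{\infty}(B_{8})$. The field $\sigma_{j}:=DF_{j}(Du_{j})$ is divergence free. We have
\begin{align}
	\label{en}
	\limsup_{j\to\infty}\int_{B_{8}}F(Du_{j})\,dx\leqslant\int_{B_{8}}F(Du)\,dx,\qquad\norm{Du_{j}}_{L^{p}(B_{8})}\leqslant c\ \text{ for large }j.
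\end{align}

\textbf{Step 2: The conjugate function.} By \eqref{en}, $\int_{\partial B_{\rho}}|Du_{j}|\leqslant c$ for some $\rho\in(6,8)$. The maximum principle then gives $\osc_{B_{6}}u_{j}\leqslant c$. For all $\xi,\zeta\in\R^{2}$ and $\sigma=DF_{j}(\xi)$, convexity gives
\begin{align}
	\label{conv}
	\sigma\cdot\xi\geqslant F_{j}(\xi)-F_{j}(\zeta)+\sigma\cdot\zeta\geqslant L^{-1}|\xi|^{p}-c(1+|\zeta|^{q})+\sigma\cdot\zeta .
\end{align}
Optimizing in $\zeta$ yields $\sigma\cdot\xi\geqslant c^{-1}|\sigma|^{q'}-c$, where $q'=q/(q-1)$. Let $\phi\in C_{c}^{\infty}(B_{6})$ be a nonnegative cutoff equal to $1$ on $B_{4}$. Testing the equation with $\phi^{q}(u_{j}-u_{j}(0))$, we obtain
\[
	\int(\phi^{q-1}|\sigma_{j}|)^{q'}\,dx\leqslant c+c\int\phi^{q-1}|\sigma_{j}|\,dx .
\]
Young's inequality now gives $\int_{B_{4}}|\sigma_{j}|\leqslant c$.

Define $v_{j}$ by $Dv_{j}=\mathsf{J}\sigma_{j}$, where $\mathsf{J}$ is the counterclockwise rotation by $\pi/2$. Let $A:=D^{2}F_{j}(Du_{j})$. Then $\tr(AD^{2}u_{j})=0$. Also $\tr(AD^{2}v_{j})=\tr(A\mathsf{J}AD^{2}u_{j})=0$, because $A\mathsf{J}A$ is skew. So $v_{j}$ obeys the maximum principle too. Choosing $\rho\in(2,4)$ with $\int_{\partial B_{\rho}}|Dv_{j}|\leqslant c$, we find a constant $N$ such that $f:=(u_{j},v_{j})$ satisfies
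\begin{align}
	\label{oscf}
	|f(x)-f(x')|<N\qquad\text{for }x,x'\in\overline{B}_{\rho}.
\end{align}

\textbf{Step 3: Large slopes.} In \eqref{conv}, take $|\zeta|=N$ with $\sigma\cdot\zeta=N|\sigma|$. Since $p>1$, there is a constant $M$ such that
\[
	\sigma\cdot\xi\geqslant N(|\xi|+|\sigma|)\qquad\text{whenever }|\xi|>M.
\]
Let $x_{0}\in B_{1}$ be such that $\xi:=Du_{j}(x_{0})$ satisfies $|\xi|>M$, and let $\sigma:=\sigma_{j}(x_{0})$. We claim that $S:=D^{2}u_{j}(x_{0})$ vanishes.

The matrix $Df(x_{0})$ has determinant $\xi\cdot\sigma>0$ and norm at most $|\xi|+|\sigma|$. Its smallest singular value is therefore at least $N$. Put
\[
	\Psi(x):=f(x)-f(x_{0})-Df(x_{0})(x-x_{0}).
\]
Since $|x-x_{0}|\geqslant1$ on $\partial B_{\rho}$, \eqref{oscf} shows that $\Psi$ is homotopic to $-Df(x_{0})(x-x_{0})$ through maps with no zeros on $\partial B_{\rho}$. Hence $\deg(\Psi,B_{\rho},0)=1$. By monotonicity of $DF_{j}$,
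\begin{align}
	\label{jac}
	\det D\Psi=(Du_{j}-\xi)\cdot(\sigma_{j}-\sigma)\geqslant0.
\end{align}

Suppose that $S\neq0$. Since $\tr(A(x_{0})S)=0$ and $n=2$, the matrix $S$ is invertible. We have $\Psi(x_{0}+z)=\Psi_{2}(z)+O(|z|^{3})$, where $\Psi_{2}$ is a homogeneous quadratic map with
\[
	\det D\Psi_{2}(z)=Sz\cdot A(x_{0})Sz>0\qquad\text{for }z\neq0.
\]
In particular $2\Psi_{2}(z)=D\Psi_{2}(z)z\neq0$ for $z\neq0$. Each value $\Psi_{2}(z)$ with $z\neq0$ has the two preimages $\pm z$, and every preimage counts positively. So $\Psi_{2}$ has degree at least $2$ at the origin, and $\deg(\Psi,B_{\epsilon}(x_{0}),0)\geqslant2$ for small $\epsilon>0$. By \eqref{jac}, the degree of $\Psi$ on $B_{\rho}\setminus\overline{B}_{\epsilon}(x_{0})$ is nonnegative. This contradicts $\deg(\Psi,B_{\rho},0)=1$ and proves the claim.

It follows that $\max\{|Du_{j}|,M\}$ is constant in $B_{1}$. By \eqref{en}, $|Du_{j}|\leqslant c$ in $B_{1}$.

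\textbf{Step 4: Conclusion.} A subsequence of $u_{j}$ converges weakly in $W^{1,p}(B_{8})$ to some $\tilde u\in u+W^{1,p}_{0}(B_{8})$ with $|D\tilde u|\leqslant c$ in $B_{1}$. By \eqref{en}, lower semicontinuity and the minimality of $u$, the functions $u$ and $\tilde u$ have the same energy in $B_{8}$. By convexity, so does $\frac12(u+\tilde u)$. Hence $F$ is affine on the segment from $D\tilde u(x)$ to $Du(x)$ for a.e. $x$.

By convexity and \eqref{growth}, $F$ has a controlled Lipschitz constant on each bounded set. Computing the slope of $F$ along the segment at its end $D\tilde u(x)$, we obtain
\[
	L^{-1}|Du|^{p}-L\leqslant F(Du)\leqslant c(1+|Du|)\qquad\text{a.e. in }B_{1}.
\]
Since $p>1$, this gives $|Du|\leqslant c$ a.e. in $B_{1}$. \qed

\begin{thebibliography}{99}

\bibitem{Az} D. Azagra, \emph{Global and fine approximation of convex functions}, Proc. Lond. Math. Soc. (3) \textbf{107} (2013), 799--824.

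\bibitem{BBLL} S. Baasandorj, S.-S. Byun, K.-A. Lee and S.-C. Lee, \emph{$C^{1,\alpha}$-regularity for a class of degenerate/singular fully nonlinear elliptic equations}, arXiv preprint, September 2022.

\bibitem{BS} P. Bella and M. Sch\"affner, \emph{On the regularity of minimizers for scalar integral functionals with $(p,q)$-growth}, Anal. PDE \textbf{13} (2020), 2241--2257.

\bibitem{BBLV} P. Bousquet, L. Brasco, C. Leone and A. Verde, \emph{On the Lipschitz character of orthotropic $p$-harmonic functions}, Calc. Var. Partial Differential Equations \textbf{57} (2018), Paper No. 88.

\bibitem{CE} M. Chipot and L. C. Evans, \emph{Linearisation at infinity and Lipschitz estimates for certain problems in the calculus of variations}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{102} (1986), 291--303.

\bibitem{DF} C. De Filippis, \emph{Necessity of Ladyzhenskaya \& Ural'tseva's sufficient conditions in nonuniform ellipticity}, arXiv:2608.30898.

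\bibitem{DS} D. De Silva and O. Savin, \emph{Minimizers of convex functionals arising in random surfaces}, Duke Math. J. \textbf{151} (2010), 487--532.

\bibitem{DKZ} G. Dolzmann, J. Kristensen and K. Zhang, \emph{BMO and uniform estimates for multi-well problems}, Manuscripta Math. \textbf{140} (2013), 83--114.

\bibitem{FF} I. Fonseca and N. Fusco, \emph{Regularity results for anisotropic image segmentation models}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{24} (1997), 463--499.

\bibitem{FFM} I. Fonseca, N. Fusco and P. Marcellini, \emph{An existence result for a nonconvex variational problem via regularity}, ESAIM Control Optim. Calc. Var. \textbf{7} (2002), 69--95.

\bibitem{Gi} M. Giaquinta, \emph{Growth conditions and regularity, a counterexample}, Manuscripta Math. \textbf{59} (1987), 245--248.

\bibitem{GG} M. Giaquinta and E. Giusti, \emph{On the regularity of the minima of variational integrals}, Acta Math. \textbf{148} (1982), 31--46.

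\bibitem{Gs} E. Giusti, \emph{Direct methods in the calculus of variations}, World Scientific, 2003.

\bibitem{IS} C. Imbert and L. Silvestre, \emph{$C^{1,\alpha}$ regularity of solutions of some degenerate fully non-linear elliptic equations}, Adv. Math. \textbf{233} (2013), 196--206.

\bibitem{IKO} T. Iwaniec, L. V. Kovalev and J. Onninen, \emph{Lipschitz regularity for inner-variational equations}, Duke Math. J. \textbf{162} (2013), 643--672.

\bibitem{KS} L. Koch and M. Sch\"affner, \emph{Regularity for monotone operators and applications to homogenization of $p$-Laplace type equations}, arXiv:2504.18401.

\bibitem{LT} X. Lamy and R. Tione, \emph{Hyperbolic regularization effects for degenerate elliptic equations}, arXiv:2601.04753.

\bibitem{LOS} M. Lee, J. Ok and B. Stroffolini, \emph{Lipschitz regularity for orthotropic functionals with general growth}, arXiv:2607.04773.

\bibitem{Ma} P. Marcellini, \emph{Regularity and existence of solutions of elliptic equations with $p,q$-growth conditions}, J. Differential Equations \textbf{90} (1991), 1--30.

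\bibitem{Mo} C. Mooney, \emph{Minimizers of convex functionals with small degeneracy set}, Calc. Var. Partial Differential Equations \textbf{59} (2020), Paper No. 74.

\bibitem{SS} C. Scheven and T. Schmidt, \emph{Asymptotically regular problems I: Higher integrability}, J. Differential Equations \textbf{248} (2010), 745--791.

\bibitem{SY} V. \v{S}ver\'ak and X. Yan, \emph{Non-Lipschitz minimizers of smooth uniformly convex functionals}, Proc. Natl. Acad. Sci. USA \textbf{99} (2002), 15269--15276.

\bibitem{Wh} H. Whitney, \emph{Analytic extensions of differentiable functions defined in closed sets}, Trans. Amer. Math. Soc. \textbf{36} (1934), 63--89.

\end{thebibliography}

\end{document}
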